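\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\G}{G}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Db}{\mathfrak{Db}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\hb}{\overline{\mathfrak h}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
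\newcommand{\an}{\mathrm{an}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-tempered Ext branching for complex GL]{An Ext analogue of the non-tempered Gan--Gross--Prasad conjecture for the complex general linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which pairs of Arthur type representations of $\GL_{n+1}(\C)$ and $\GL_n(\C)$ have a non-zero Ext-group over $\GL_n(\C)$. For every such pair we find the top non-vanishing degree, and we show that the top Ext-group is one-dimensional. This answers, over the complex field, a question of Gan, Gross and Prasad. The proof rests on a formula, for general complex reductive groups, which expresses the Ext-multiplicities of a unitary degenerate principal series through a derived quantum Hamiltonian reduction.
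\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field, and let $\pi$ and $\pi'$ be Arthur type representations of $\GL_{n+1}(F)$ and $\GL_n(F)$. The non-tempered Gan--Gross--Prasad conjecture, which is now a theorem, says when $\Hom_{\GL_n(F)}(\pi,\pi')$ is non-zero. In \cite[Remark 5.8]{ggp20}, working over a $p$-adic field, its authors ask for the corresponding condition for the higher Ext-groups. We answer this question for $F=\C$. The work has two parts:
\begin{enumerate}
\item A formula for the Ext-multiplicities of unitary degenerate principal series of complex reductive groups (see Theorem \ref{thm reduction}).
\item A necessary and sufficient condition on Arthur parameters for Ext non-vanishing (see Theorem \ref{thm branching}).
\end{enumerate}
The first part turns the branching problem into a question about ideals in an enveloping algebra, and the second part solves that question. We do not settle the problem for $p$-adic $F$ or for $F=\mathbb R$.

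\subsection{Extensions and Hamiltonian Reduction}

Let $G$ be a connected complex reductive group, $P$ a parabolic subgroup and $X=G/P$. Let $\chi$ be a unitary character of $P$, and let $I(\chi)$ be the smooth normalized induced representation of $G$. The differential of $\chi$ has the form $\lambda-\overline\lambda$ for a unique complex linear form $\lambda$. Let $A_\lambda$ be the algebra of global algebraic differential operators on $X$ acting on half-forms twisted by $\lambda$. We call $\lambda$ \emph{dominant} if $\operatorname{Re}\langle\lambda,\alpha^\vee\rangle\geq 0$ for every root $\alpha$ of $\g/\mathfrak p$.

Let $H\subset G$ be a connected reductive algebraic subgroup. We set
\[ H_i(\h,A_\lambda)=\Tor_i^{U(\h)}(A_\lambda,\C), \]
where $\h$ acts on $A_\lambda$ by right multiplication. The group $H$ acts on these spaces by conjugation. The invariants in degree zero form the quantum Hamiltonian reduction $(A_\lambda/A_\lambda\h)^H$.

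\begin{example}
Take $P=G$ and $\chi=1$. Then $A_\lambda=\C$ and $\Ext^*_H(\C,\C)$ is the cohomology of a maximal compact subgroup of $H$. By Poincar\'e duality, its component of degree $\dim H-i$ has the same dimension as $H_i(\h,\C)$. Thus the Hamiltonian reduction accounts for the \emph{top} Ext-group.
\end{example}

Our first main result shows that this is a general phenomenon.

\begin{theorem}\label{thm reduction}
Suppose that $H$ has finitely many orbits on $X$, all with connected stabilizers, and that $\lambda$ is dominant. Put $d=\dim H-\dim X$. Then, for every integer $i$,
\[ \dim\Ext_H^{d-i}(I(\chi)^\vee,\C)=\dim H_i(\h,A_\lambda)^H<\infty. \]
In particular the Ext-groups vanish in degrees greater than $d$. Moreover, the following are equivalent:
\begin{enumerate}
\item $\Ext^j_H(I(\chi)^\vee,\C)\neq0$ for some $j$;
\item $\Ext^d_H(I(\chi)^\vee,\C)\neq0$;
\item $A_\lambda\neq A_\lambda\h$.
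\end{enumerate}
\end{theorem}

\begin{remark}
If $H$ is spherical, dominance can always be arranged, because $I(\chi)$ does not depend on the choice of a parabolic subgroup with given Levi factor. The hypothesis on stabilizers cannot simply be omitted. For the diagonal torus of $\SL_2(\C)$ and a principal series with $\chi(-1)=-1$, condition (3) holds, but the central character forces all Ext-groups to vanish.
\end{remark}

\begin{remark}
Regular holonomic $\D$-modules have been used before in homological branching problems, notably by W.-W.~Li \cite{li22}. The analytic input in our proof is Kashiwara's Hermitian duality \cite{ka87}. What is particular to our setting is that, for unitary $\chi$, the holomorphic and the antiholomorphic equations of $H$-invariance are dual to each other.
\end{remark}

\subsection{Homological Branching Law}

We list the earlier results that are closest to our problem.
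\begin{enumerate}
\item Prasad \cite{pr18} began the study of Ext branching laws. He conjectured that higher Ext-groups vanish for generic representations, and Chan and Savin \cite{csa21} proved this over $p$-adic fields.
\item Over $p$-adic fields, the non-tempered conjecture of \cite{ggp20} for general linear groups was proved by Chan \cite{ch22}, after work of Gurevich \cite{gu22}.
\item Qadri \cite{qa25} introduced strong Ext relevance, again over $p$-adic fields. Chan and Qadri \cite{cq26} proved that it implies Ext non-vanishing. It is not a necessary condition, and \cite{cq26} asks for a complete criterion. That paper was the starting point of the present one.
\item Over archimedean fields, multiplicity one is due to Sun and Zhu \cite{sz12}. The non-tempered conjecture is established in the works of Chen and Chen \cite{cc25} and Boisseau \cite{bo25}.
\item Wu and Zhang \cite{wz25} proved, over archimedean fields, the finiteness of the Ext-groups, the Euler--Poincar\'e formula, and the vanishing of higher Ext-groups for generic representations.
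\end{enumerate}

An Arthur parameter of $\GL_n(\C)$ is an $n$-dimensional representation
\[ \psi=\bigoplus_i\chi_{x_i}\otimes S_{a_i} \]
of $\C^\times\times\SL_2(\C)$. Here $S_a$ is the irreducible representation of dimension $a$, and $\chi_x(z)=z^x\overline z^{\,-\overline x}$, for $x\in\frac12\Z+\sqrt{-1}\,\mathbb R$, runs over the unitary characters of $\C^\times$. Let $\Inf(\psi)$ be the multiset of the $n$ numbers
\[ x_i+\tfrac{a_i-1}{2},\quad x_i+\tfrac{a_i-3}{2},\quad\ldots,\quad x_i-\tfrac{a_i-1}{2}. \]
It is the holomorphic half of the infinitesimal character, and it determines the other half. Let $\psi^-=\bigoplus_i\chi_{x_i}\otimes S_{a_i-1}$, with $S_0=0$, be the parameter of the highest derivative. Our second main result is the following.

\begin{theorem}\label{thm branching}
Let $\pi$ and $\pi'$ be Arthur type representations of $\GL_{n+1}(\C)$ and $\GL_n(\C)$, with parameters $\psi=\bigoplus_i\chi_{x_i}\otimes S_{a_i}$ and $\psi'=\bigoplus_j\chi_{y_j}\otimes S_{b_j}$. Then $\Ext^k_{\GL_n(\C)}(\pi,\pi')\neq0$ for some $k\geq0$ if and only if
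\begin{equation}\label{eq criterion}
\Inf(\psi^-)\subset\Inf(\psi')\qquad\text{and}\qquad\Inf(\psi'^{\,-})\subset\Inf(\psi)
\end{equation}
as multisets. In that case the largest such $k$ is
\[ d=\sum_i\binom{a_i}{2}+\sum_j\binom{b_j}{2}, \]
and $\dim\Ext^d_{\GL_n(\C)}(\pi,\pi')=1$.
\end{theorem}

\begin{remark}
The pair $(\psi,\psi')$ is relevant in the sense of \cite{ggp20} if $\psi=\psi_1\oplus\psi_2^-$ and $\psi'=\psi_1^-\oplus\psi_2$ for some $\psi_1,\psi_2$. This implies \eqref{eq criterion}, but is much more restrictive. For instance, take
\[ \psi=(\chi_0\otimes S_2)\oplus\chi_x,\qquad\psi'=\chi_{1/2}\otimes S_2 . \]
This pair is never relevant. But $\Inf(\psi)=\{\frac12,-\frac12,x\}$ and $\Inf(\psi')=\{1,0\}$, so \eqref{eq criterion} holds and $\Ext^2_{\GL_2(\C)}(\pi,\pi')\cong\C$ for every $x$.
\end{remark}

\begin{remark}
For tempered representations, \eqref{eq criterion} is automatic and $d=0$. So the theorem extends the tempered branching law to all Arthur parameters, with multiplicity one moving to degree $d$. The dimensions in the other degrees are given by Theorem \ref{thm reduction}. We make them more explicit for a class of cohomological representations in Corollary \ref{cor cohomological}.
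\end{remark}

\begin{remark}
Chan and Prasad conjectured that two Arthur type representations of a $p$-adic $\GL_n$ have a non-zero Ext-group exactly when they have the same cuspidal support (see \cite[Conjecture 1.1]{cz26} and the discussion there). Corollary \ref{cor same group} proves the complex analogue.
\end{remark}

\subsection{Organization of the Paper}

Section \ref{s tdo} collects facts on twisted differential operators. Section \ref{s gl} deals with Arthur type representations and their annihilators. In Section \ref{s hermitian} we compute the Hermitian duals of simple equivariant $\D$-modules, and in Section \ref{s reduction} we deduce Theorem \ref{thm reduction}. Section \ref{s relevance} studies the combinatorics of \eqref{eq criterion}, and Section \ref{s proof} proves Theorem \ref{thm branching}. The appendix contains the proof of a known vanishing theorem in the form that we need.

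\section{Twisted Differential Operators on Flag Varieties}\label{s tdo}

\subsection{Basic Notations and Conventions}

\begin{itemize}
\item Dimensions are complex dimensions. A bar denotes the complex conjugate of a vector space, an algebra or a sheaf.
\item We write $\G_n=\GL_n(\C)$ and $U_n=U(\mathfrak{gl}_n(\C))$, and we embed $\G_n$ in $\G_{n+1}$ by $g\mapsto\operatorname{diag}(g,1)$.
\item We fix a Levi factor $L$ of $P$ and a maximal torus of $L$. The positive roots are the roots of $\g/\mathfrak p$ together with a positive system for $L$. Their half sums are $\rho_X$ and $\rho_L$, and $\rho=\rho_X+\rho_L$.
\item The irreducible rational representation $V_\nu$ of highest weight $\nu$ has infinitesimal character $\nu+\rho$.
\item $T=P/[P,P]$ is a torus, with Lie algebra $\ft$. For an algebraic character $\nu$ of $T$ we put $\OO(\nu)=G\times_P\C_\nu$. Then $\Gamma(X,\OO(\nu))=V_\nu$ for dominant $\nu$, and the canonical bundle is $\OO(-2\rho_X)$.
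\item Sheaves are algebraic and quasi-coherent unless indicated otherwise. The superscript $\an$ denotes analytification.
\end{itemize}

\subsection{Ext-groups}

Let $K$ be a maximal compact subgroup of $H$. The complexified Lie algebra of the real group $H$ is $\h\oplus\hb$. For a Casselman--Wallach representation $\sigma$ of $G$ with continuous dual $\sigma^*$, we put
\[ \Ext^i_H(\sigma,\C)=H^i(\h\oplus\hb,K;\sigma^*). \]
The complex on the right is the continuous dual of the Koszul complex computing the Schwartz homology of $\sigma$ \cite{cs21}. As in \cite{wz25}, we write $\Ext^i_H(\pi,\pi')$ for $\Ext^i_H(\pi\widehat\otimes\pi'^\vee,\C)$.

\subsection{The Sheaves $\D_\lambda$}

A reference for this subsection and the next is \cite{ka89}. Let $p:\widetilde X=G/[P,P]\to X$ be the natural $T$-torsor, and put $\widetilde\D=(p_*\D_{\widetilde X})^T$. A local section of $p$ identifies $\widetilde\D$ with $\D_X\otimes S(\ft)$. For $\lambda\in\ft^*$, let $\D_\lambda$ be the central reduction of $\widetilde\D$ which acts on the local holomorphic functions on $\widetilde X$ satisfying
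\[ f(x\exp\xi)=e^{-(\lambda-\rho_X)(\xi)}f(x),\qquad\xi\in\ft. \]
When $\lambda-\rho_X$ is integral, this is the sheaf of differential operators on $\OO(\lambda-\rho_X)$. We identify $S(\ft)$ with $R=\OO(\ft^*)$ in such a way that $\D_\lambda$ is the fibre of $\widetilde\D$ at $\lambda$. We put $A_\lambda=\Gamma(X,\D_\lambda)$. The action of $G$ gives a homomorphism $U(\g)\to A_\lambda$, with infinitesimal character $\lambda+\rho_L$.

Transposition is an anti-isomorphism $\D_\lambda\to\D_{-\lambda}$, which acts by $-1$ on $\g$. If $M$ is a holonomic $\D_\lambda$-module, then $\mathcal Ext^j_{\D_\lambda}(M,\D_\lambda)=0$ for $j\neq\dim X$. The remaining Ext-sheaf is a holonomic $\D_{-\lambda}$-module $\mathbb DM$. The functor $\mathbb D$ is an exact anti-equivalence, and it preserves supports and equivariance.

\begin{lemma}\label{lem vanishing}
Let $\lambda$ be dominant and let $M$ be a $\D_\lambda$-module. Then $H^i(X,M)=0$ for all $i>0$.
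\end{lemma}

This is a form of the theorem of Beilinson and Bernstein \cite{bb81}; see also \cite{bi90}. We do not assume that $\lambda+\rho_L$ is dominant, so we give the proof in the appendix.

Every quasi-coherent sheaf is the union of its coherent subsheaves, and $X$ is compact. Hence GAGA gives
\begin{equation}\label{eq gaga}
H^i(X^\an,M^\an)=H^i(X,M)\qquad\text{for all } i.
\end{equation}

\subsection{Equivariant Modules}\label{ss equivariant}

A $\D_\lambda$-module is \emph{$H$-equivariant} if it carries a compatible algebraic action of $H$ whose differential is the action of $\h$ through $\D_\lambda$. Its global sections then form a rational $H$-module.

Suppose that $H$ has finitely many orbits on $X$, with connected stabilizers. Then every coherent $H$-equivariant $\D_\lambda$-module is regular holonomic, and its composition factors are equivariant. The simple equivariant modules are the minimal extensions of the irreducible equivariant twisted connections on the orbits (see \cite{ka89}, and \cite[Section 11.6]{htt08} for the untwisted case). Since the stabilizers are connected, an orbit $O$ carries at most one such connection, and it has rank one. When it exists we denote its minimal extension by $\LL_\lambda(O)$. By uniqueness,
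\begin{equation}\label{eq dual simple}
\mathbb D\LL_\lambda(O)\cong\LL_{-\lambda}(O),
\end{equation}
and one side exists if and only if the other does. Sums over $O$ will run over the orbits for which these modules exist.

\section{Representations of $\GL_n(\C)$ and their Annihilators}\label{s gl}

\subsection{Segments and Multisegments}

A \emph{segment} is a set $\Delta=\{x,x+1,\ldots,x+a-1\}\subset\C$. Its length is $a$ and its centre is $x+\frac{a-1}2$. Let $\Delta^-$ be the segment of length $a-1$ with the same centre. It consists of the midpoints of consecutive elements of $\Delta$.

A \emph{multisegment} is a finite family $\m=(\Delta_1,\ldots,\Delta_r)$ of segments; empty segments are discarded. We define $\m^-$ and $-\m$ segment by segment. The \emph{support} $\supp\m$ is the multiset union of the $\Delta_i$, and the \emph{size} of $\m$ is the cardinality of $\supp\m$. For $x\in\C$ and an integer $k\geq0$, put
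\[ r_\m(x,k)=\#\{i : x\in\Delta_i\text{ and }x+k\in\Delta_i\}. \]
For $\m$ and $\m'$ of the same size, we write $\m\leq\m'$ if $r_\m(x,k)\leq r_{\m'}(x,k)$ for all $x$ and $k$.

\subsection{Arthur Parameters and Arthur Type Representations}

The representation attached to $\psi=\bigoplus_{i=1}^r\chi_{x_i}\otimes S_{a_i}$ is the normalized induced representation
\[ \pi_\psi=(\chi_{x_1}\circ{\det}_{a_1})\times\cdots\times(\chi_{x_r}\circ{\det}_{a_r}). \]
It is irreducible and unitarizable, and it does not depend on the order of the factors \cite{vo86}. The \emph{multisegment of $\pi_\psi$} is the family $\m$ of segments with centres $x_i$ and lengths $a_i$. Thus $\Inf(\psi)=\supp\m$ and $\Inf(\psi^-)=\supp\m^-$. The contragredient of $\pi_\psi$ has multisegment $-\m$.

\subsection{The Ideal of a Multisegment}

Let $\m$ be any multisegment of size $N$. Let $P\subset\G_N$ be the block lower triangular subgroup whose block sizes are the lengths of the segments, and let $\lambda\in\ft^*$ be the list of their centres. Then $\lambda+\rho_L$ lists the elements of the segments, each segment in decreasing order. We put
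\[ A(\m)=A_\lambda,\qquad J(\m)=\ker\bigl(U_N\to A(\m)\bigr). \]
Transposition is an anti-isomorphism $A(\m)\to A(-\m)$.

The algebra $A(\m)$ acts faithfully on the $\D_\lambda$-module of delta functions at a point of $X$. Hence $J(\m)$ is the annihilator of a generalized Verma module of scalar type. These annihilators were determined by Oshima.

\begin{theorem}[\cite{os05}]\label{thm oshima}
For $0\leq k<N$, consider the Capelli minors of size $N-k$ in $U_N[u]$, with $u$ normalized in a way that depends only on $N$ and $k$. Divide each of them by
\[ \prod_{x\in\C}(u-x)^{r_\m(x,k)}. \]
The coefficients of all the remainders generate $J(\m)$. In particular, $J(\m)$ does not depend on the order of the segments, and
\[ \m\leq\m'\quad\Longrightarrow\quad J(\m)\subset J(\m'). \]
\end{theorem}

We shall use only the last sentence.

\subsection{Families}

Fix $P\subset\G_N$ and let $\lambda$ vary. Put $\mathbf A=\Gamma(X,\widetilde\D)$, an algebra over $R=\OO(\ft^*)$. If $\nu$ is a dominant algebraic character of $T$, then $\mathbf A$ acts on $V_\nu$ through $A_{\nu+\rho_X}$. The following lemma is standard; compare \cite{bobr82}.

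\begin{lemma}\label{lem family}
\begin{enumerate}
\item There is a subspace $U^0\subset U_N$ such that $U^0\otimes R\to\mathbf A$ is bijective and $U^0\to A_\lambda$ is bijective for every $\lambda$. In particular $A(\m)=U_N/J(\m)$, and $A_\lambda$ is the fibre of $\mathbf A$ at $\lambda$.
\item An element of $\mathbf A$ which acts by zero on all the $V_\nu$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Filter by the order of differential operators along $X$, with $R$ in degree zero. Then $\gr A_\lambda\subset\OO(T^*X)$ and $\gr\mathbf A\subset\OO(T^*X)\otimes R$. For $\G_N$, the moment map of $T^*X$ is proper and birational onto a nilpotent orbit closure, and this closure is normal \cite{kp79}. So the symbol map $S(\g)\to\OO(T^*X)$ is surjective. Take for $U^0$ the symmetrization of a graded complement to its kernel. Both maps are then bijective on associated graded spaces.

(2) Suppose that the element has order at most $k$. If the entries of $\nu$ on consecutive blocks differ by at least $k$, then $\OO(\nu)$ is the product of the $k$-th power of a very ample line bundle with a globally generated one. Its global sections therefore realize every $k$-jet at every point, and the element vanishes in $A_{\nu+\rho_X}$. These points $\nu+\rho_X$ are Zariski dense in $\ft^*$, so (1) finishes the proof.
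\end{proof}

\section{Hermitian Duality for Equivariant Modules}\label{s hermitian}

In this section and the next, $G$, $P$, $\chi$ and $H$ are as in Theorem \ref{thm reduction}.

\subsection{Kashiwara's Functor}

Let $Y$ be a complex manifold and $\Db_Y$ its sheaf of generalized functions. The holomorphic differential operators $\D_Y$ and the antiholomorphic ones $\overline{\D_Y}$ act on $\Db_Y$, and the two actions commute. For a $\D_Y$-module $N$, put
\[ \mathcal C(N)=\mathcal Hom_{\overline{\D_Y}}(\overline N,\Db_Y). \]
This is again a $\D_Y$-module.

\begin{theorem}[{\cite{ka87}; see also \cite[Chapter VII]{bj93}}]\label{thm kashiwara}
Let $N$ be regular holonomic. Then $\mathcal Ext^j_{\overline{\D_Y}}(\overline N,\Db_Y)=0$ for $j>0$, and $\mathcal C(N)$ is regular holonomic. Its de Rham complex is given by
\[ \DR\,\mathcal C(N)\cong\overline{\DR\,\mathbb DN}. \]
On regular holonomic modules, $\mathcal C$ commutes with inverse image by a submersion.
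\end{theorem}

\subsection{Distribution Sections}

Let $\B$ be the sheaf on $X^\an$ of generalized functions $f$ on $\widetilde X$ satisfying
\[ f(x\exp\xi)=e^{-(\lambda-\rho_X)(\xi)}\;\overline{e^{-(-\lambda-\rho_X)(\xi)}}\;f(x),\qquad\xi\in\ft. \]
Since $d\chi=\lambda-\overline\lambda$, these are the distribution sections of the bundle of half-densities twisted by $\chi$. Thus
\[ V=\Gamma(X^\an,\B) \]
is the continuous dual of $I(\chi)^\vee$.

The sheaf $\B$ is fine. It has commuting actions of $\D_\lambda^\an$ and $\overline{\D^\an_{-\lambda}}$, through which $\g$ and $\overline\g$ act. For a $\D_{-\lambda}$-module $N$, we define the $\D_\lambda^\an$-module
\[ \mathcal C(N)=\mathcal Hom_{\overline{\D^\an_{-\lambda}}}(\overline{N^\an},\B). \]
A local section of $p$ identifies $\B$, with its two actions, with $\Db_X$. By Theorem \ref{thm kashiwara}, for regular holonomic $N$ we therefore have
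\begin{equation}\label{eq no higher}
\mathcal Ext^j_{\overline{\D^\an_{-\lambda}}}(\overline{N^\an},\B)=0\qquad(j>0).
\end{equation}
In particular $\mathcal C$ is exact on such modules.

\subsection{Statement and Proof of the Result}

\begin{proposition}\label{prop hermitian}
We have $\mathcal C(\LL_{-\lambda}(O))\cong\LL_\lambda(O)^\an$.
\end{proposition}

\begin{proof}
We work analytically. A $\D_\lambda$-module $M$ pulls back to an ordinary $\D_{\widetilde X}$-module $p^*M$. This functor is fully faithful, since $M$ is recovered as an eigensheaf for $\ft$ in $p_*p^*M$. It commutes with $\mathbb D$.

Let $N$ be a regular holonomic $\D_{-\lambda}$-module. The inclusion $\B\subset p_*\Db_{\widetilde X}$ induces a map $p^*\mathcal C(N)\to\mathcal C(p^*N)$. Locally on $\widetilde X$, we may choose a section of $p$ and branches of the two exponential factors defining $\B$. This map then becomes the inverse image map of Theorem \ref{thm kashiwara} for a projection, so it is an isomorphism. Using \eqref{eq dual simple}, we obtain
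\[ \DR\bigl(p^*\mathcal C(\LL_{-\lambda}(O))\bigr)\cong\overline{\DR\bigl(p^*\LL_\lambda(O)\bigr)}. \]
By the Riemann--Hilbert correspondence, it remains to show that $\DR(p^*\LL_\lambda(O))$ is isomorphic to its complex conjugate. This complex is the intersection complex of a rank one local system $E$ on $\widetilde O=p^{-1}(O)$. So it suffices to show that $E$ has real monodromy.

Choose $\widetilde x\in\widetilde O$ above $x\in O$. The orbit map
\[ H\times T\to\widetilde O,\qquad(h,t)\mapsto h\widetilde xt, \]
is a fibration whose fibre is isomorphic to the stabilizer $H_x$. This fibre is connected, so the map is surjective on fundamental groups. By equivariance, the pullback of $E$ has trivial monodromy along $H$. Along the loop in $T$ given by a cocharacter $\gamma$, its monodromy is $e^{\pm2\pi\sqrt{-1}\langle\lambda-\rho_X,\gamma\rangle}$.

We have $\langle\rho_X,\gamma\rangle\in\frac12\Z$. Put $c=e^{2\pi\sqrt{-1}\langle\lambda,\gamma\rangle}$. Since $\exp(2\pi\sqrt{-1}\,\gamma)=1$ in $T$,
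\[ 1=\chi\bigl(\exp(2\pi\sqrt{-1}\,\gamma)\bigr)=c/\overline c. \]
Hence $c$ is real, and so is the monodromy of $E$.
\end{proof}

\section{On Extensions and Hamiltonian Reduction}\label{s reduction}

\subsection{The Koszul Complex}

Let $\mathcal K_\bullet(\lambda)=\D_\lambda\otimes\bigwedge^\bullet\h$ be the Chevalley--Eilenberg complex for the action of $\h$ by right multiplication. It is a complex of free left $\D_\lambda$-modules of finite rank. Let $\F_i(\lambda)$ be its $i$-th homology sheaf, so that $\F_0(\lambda)=\D_\lambda/\D_\lambda\h$.

\begin{lemma}\label{lem koszul}
The modules $\F_i(\lambda)$ are $H$-equivariant and regular holonomic. For every integer $i$,
\[ \mathbb D\F_i(\lambda)\cong\F_{d-i}(-\lambda). \]
\end{lemma}

\begin{proof}
The group $H$ acts on $\mathcal K_\bullet(\lambda)$ by conjugation on both factors. For $\xi\in\h$, the differential of this action differs from left multiplication by $\xi$ by the operator
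\[ a\otimes w\longmapsto-a\xi\otimes w+a\otimes\operatorname{ad}(\xi)w. \]
This operator is null-homotopic by Cartan's formula. So the homology sheaves are equivariant. They are coherent, hence regular holonomic by Section \ref{ss equivariant}. This does not use dominance, so it also applies to $-\lambda$.

The complex $\mathcal Hom_{\D_\lambda}(\mathcal K_\bullet(\lambda),\D_\lambda)$ is the cochain complex of $\h$ acting on $\D_\lambda$ by left multiplication. As $\h$ is reductive, it acts trivially on its top exterior power. Transposition and Poincar\'e duality thus identify this complex with $\mathcal K_{\dim H-\bullet}(-\lambda)$. Its cohomology in degree $\dim X+i$ is therefore $\F_{d-i}(-\lambda)$. On the other hand, $\mathcal Ext^j(\F_i(\lambda),\D_\lambda)$ vanishes unless $j=\dim X$. The hypercohomology spectral sequence shows that the same cohomology sheaf is $\mathbb D\F_i(\lambda)$.
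\end{proof}

\subsection{Idea of the Proof}

An $H$-invariant distribution satisfies two systems of equations, one from $\h$ and one from $\hb$. We solve the second system first, locally and in the derived sense. By Kashiwara's theorem the solutions form regular holonomic $\D_\lambda$-modules. Proposition \ref{prop hermitian} and Lemma \ref{lem koszul} show that these have the same composition factors as the $\F_i(\lambda)$. Solving the first system then amounts to taking invariant global sections. That functor is exact, so composition factors are all we need to know.

\subsection{Proof of Theorem \ref{thm reduction}}

For each orbit put $e(O)=\dim\Gamma(X,\LL_\lambda(O))^H$. This number is finite, because
\begin{equation}\label{eq invariants}
\Gamma(X,\LL_\lambda(O))^H=\Hom_{\D_\lambda}(\F_0(\lambda),\LL_\lambda(O)).
\end{equation}

\subsubsection{The antiholomorphic equations}
The complex of sheaves $C^\bullet(\hb,\B)$ of Lie algebra cochains is
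\[ \mathcal Hom_{\overline{\D^\an_{-\lambda}}}\bigl(\overline{\mathcal K_\bullet(-\lambda)^\an},\B\bigr). \]
By \eqref{eq no higher} and Lemma \ref{lem koszul}, its $j$-th cohomology sheaf is $\mathcal C(\F_j(-\lambda))$. By Proposition \ref{prop hermitian}, this $\D_\lambda^\an$-module has a finite filtration with quotients $\LL_\lambda(O)^\an$, each occurring $[\F_j(-\lambda):\LL_{-\lambda}(O)]$ times. By Lemma \ref{lem vanishing} and \eqref{eq gaga}, these quotients have no higher cohomology on $X^\an$. Since $\B$ is fine, it follows that
\[ W^j:=H^j(\hb,V)\cong\Gamma\bigl(X^\an,\mathcal C(\F_j(-\lambda))\bigr) \]
as $\g$-modules. It also follows that $W^j$ has a finite filtration by $\g$-submodules whose quotients are the spaces $\Gamma(X,\LL_\lambda(O))$, with the same multiplicities.

\subsubsection{Taking invariants}
The ideal $\hb$ is a $K$-stable complement to $\mathfrak k_\C$ in $\h\oplus\hb$. Restriction of cochains therefore identifies the complex $C^\bullet(\h\oplus\hb,K;V)$ with $C^\bullet(\hb,V)^K$.

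Let $\Omega\in U(\mathfrak k_\C)$ be the Laplacian of a bi-invariant metric on $K$. Averaging over $K$ splits the complex as
\[ C^\bullet(\hb,V)=C^\bullet(\hb,V)^K\oplus C'. \]
The operator $\Omega$ is zero on the first summand. It is invertible on $C'$, with inverse given by convolution with the Green function of $K$. Both averaging and this convolution act on $V$ by transposition from smooth sections, and both commute with the differential. Thus $\Ext^j_H(I(\chi)^\vee,\C)$ is the generalized kernel of $\Omega$ on $W^j$.

The Lie algebra $\hb$ acts trivially on its own cohomology. Hence $\mathfrak k_\C$ acts on $W^j$ through the projection $\mathfrak k_\C\xrightarrow{\sim}\h$, and $\Omega$ acts as a Casimir element of $\h$. On a rational $H$-module this element is diagonalizable, and its kernel is the space of invariants. So $\Omega$ is locally finite on $W^j$, and the filtration above gives
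\begin{equation}\label{eq first count}
\dim\Ext^j_H(I(\chi)^\vee,\C)=\sum_O\,[\F_j(-\lambda):\LL_{-\lambda}(O)]\;e(O).
\end{equation}

\subsubsection{Applying duality}
Take $j=d-i$. By Lemma \ref{lem koszul} and \eqref{eq dual simple}, equation \eqref{eq first count} becomes
\begin{equation}\label{eq second count}
\dim\Ext^{d-i}_H(I(\chi)^\vee,\C)=\sum_O\,[\F_i(\lambda):\LL_\lambda(O)]\;e(O).
\end{equation}
The functor $\Gamma(X,-)$ is exact by Lemma \ref{lem vanishing}, and $H$ is reductive. So the right side is $\dim\Gamma(X,\F_i(\lambda))^H$, and $\Gamma(X,\F_i(\lambda))=H_i(\h,A_\lambda)$. This proves the dimension formula.

\subsubsection{Non-vanishing}
If $A_\lambda\neq A_\lambda\h$, then the class of $1$ is a non-zero element of $(A_\lambda/A_\lambda\h)^H$. The case $i=0$ of the formula shows that (3) implies (2). Clearly (2) implies (1). If $1\in A_\lambda\h$, then no $A_\lambda$-module has a non-zero vector killed by $\h$. In that case every $e(O)$ is zero, and all Ext-groups vanish by \eqref{eq first count}. So (1) implies (3). \qed

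\subsection{Extensions on the Same Group}

\begin{corollary}\label{cor same group}
Let $\pi$ and $\pi'$ be Arthur type representations of $\G_n$, with parameters $\bigoplus_i\chi_{x_i}\otimes S_{a_i}$ and $\bigoplus_j\chi_{y_j}\otimes S_{b_j}$. Then $\Ext^*_{\G_n}(\pi,\pi')\neq0$ if and only if $\pi$ and $\pi'$ have the same infinitesimal character. In that case the top degree is $\frac12(\sum_ia_i^2+\sum_jb_j^2)$, and the top Ext-group is one-dimensional.
\end{corollary}

\begin{proof}
Let $\m$ and $\n$ be the multisegments of $\pi$ and $\pi'$. Take $G=\G_n\times\G_n$, let $H$ be the diagonal, and write $\pi^\vee\widehat\otimes\pi'=I(\chi)$ with the blocks ordered so that $\lambda$ is dominant. There are finitely many orbits by the Bruhat decomposition. The stabilizers are intersections of two parabolic subgroups, hence connected. Transposition on the second factor gives
\[ A_\lambda/A_\lambda\h\cong A(-\m)\otimes_{U_n}A(-\n)=U_n/\bigl(J(-\m)+J(-\n)\bigr). \]
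The invariants in this space come from the centre of $U_n$, so they are spanned by $1$.

If the supports of $\m$ and $\n$ differ, the central characters show that the space is zero. Suppose that they agree. For each $l\geq1$, split the set of points of multiplicity at least $l$ in the support into maximal segments. All these segments together form a multisegment $\widetilde\m$ for which $r_{\widetilde\m}(x,k)$ is the least multiplicity of $x,x+1,\ldots,x+k$. Hence $\m\leq\widetilde\m$ and $\n\leq\widetilde\m$. By Theorem \ref{thm oshima}, both $J(-\m)$ and $J(-\n)$ lie in the proper ideal $J(-\widetilde\m)$. Now apply Theorem \ref{thm reduction}.
\end{proof}

\section{Notion of Infinitesimal Relevance}\label{s relevance}

In this section $\m$ and $\n$ are multisegments of sizes $n+1$ and $n$, with arbitrary complex centres.

\begin{definition}
The pair $(\m,\n)$ is \emph{infinitesimally relevant} if $\supp\m^-\subset\supp\n$ and $\supp\n^-\subset\supp\m$.
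\end{definition}

For the multisegments of Arthur type representations this is condition \eqref{eq criterion}. It holds for $(\m,\n)$ if and only if it holds for $(-\m,-\n)$.

\subsection{Chains}

A \emph{chain} is a non-empty finite sequence $x,\,x-\frac12,\,x-1,\ldots$ whose terms are coloured black and white alternately, starting with either colour. Its black terms form a segment, possibly empty, and so do its white terms. We call $(\m,\n)$ a \emph{chain pair} if there is a family of chains whose black segments make up $\m$ and whose white segments make up $\n$. The relevant pairs of \cite{ggp20} are the chain pairs of Arthur type that can be built from chains with an odd number of terms.

\begin{lemma}\label{lem chains}
If $(\m,\n)$ is infinitesimally relevant, then there is a chain pair $(\widetilde\m,\widetilde\n)$ with $\m\leq\widetilde\m$ and $\n\leq\widetilde\n$.
\end{lemma}

\begin{proof}
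Define a function $f$ on coloured complex numbers as follows. Its value at a black $x$ is the multiplicity of $x$ in $\supp\m$, and its value at a white $x$ is the multiplicity of $x$ in $\supp\n$. For each $l\geq1$, split the finite set $\{f\geq l\}$ into maximal chains. Let $(\widetilde\m,\widetilde\n)$ be the pair formed by all these chains. It has the same supports as $(\m,\n)$.

By construction, $r_{\widetilde\m}(x,k)$ is the minimum of $f$ on the chain from the black point $x+k$ to the black point $x$. A segment of $\m$ containing $x$ and $x+k$ contributes each black point of this chain to $\supp\m$. It contributes each white point to $\supp\m^-$, which is contained in $\supp\n$. So $f\geq r_\m(x,k)$ along the chain, and $\m\leq\widetilde\m$. The same argument with the colours exchanged gives $\n\leq\widetilde\n$.
\end{proof}

\subsection{Reformulation in Terms of the Dual Groups}

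This reformulation is not needed for the proof. Let $M$ and $N$ be $\C$-graded vector spaces whose multisets of degrees are $\supp\m$ and $\supp\n$. Let $e_M$ and $e_N$ be nilpotent operators of degree $1$ whose Jordan blocks occupy the segments of $\m$ and $\n$. For Arthur parameters, these are the nilpotent elements of the Arthur $\SL_2$.

\begin{proposition}
The pair $(\m,\n)$ is infinitesimally relevant if and only if $(e_M,e_N)$ lies in the closure of the set of pairs $(\beta\alpha,\alpha\beta)$, where $\alpha:M\to N$ and $\beta:N\to M$ are homogeneous of degree $\frac12$.
\end{proposition}

\begin{proof}
The multiplicity of $x+\frac12$ in $\supp\m^-$ is the rank of $e_M:M_x\to M_{x+1}$. On the closure in question this rank is at most $\dim N_{x+1/2}$, and likewise with $M$ and $N$ exchanged. This gives one implication. For the other, the chains of Lemma \ref{lem chains} define maps $\alpha$ and $\beta$ such that $\beta\alpha$ and $\alpha\beta$ have Jordan types $\widetilde\m$ and $\widetilde\n$. The order $\leq$ is the closure order on graded nilpotent orbits \cite{ze81}, and the result follows.
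\end{proof}

\section{Proof of Theorem \ref{thm branching}}\label{s proof}

\subsection{Preliminaries}

For multisegments $\m$ and $\n$ of sizes $n+1$ and $n$, put
\[ Q(\m,\n)=A(\m)\otimes_{U_n}A(\n)=U_{n+1}\big/\bigl(J(\m)+U_{n+1}J(\n)\bigr). \]
This space is zero if and only if the class of $1$ is zero. We shall decide when this happens by the familiar device of interpolating from finite-dimensional representations. Once the lengths of the segments are fixed, we write $\mathbf A$, $R$ and $\mathbf A'$, $R'$ for the algebras of Lemma \ref{lem family} attached to $\m$ and to $\n$.

\subsubsection{The classical branching law}
The representation $V_\mu$ of $\G_n$ occurs in the representation $V_\nu$ of $\G_{n+1}$ if and only if
\begin{equation}\label{eq interlace}
\nu_1\geq\mu_1\geq\nu_2\geq\cdots\geq\mu_n\geq\nu_{n+1},
\end{equation}
and then it occurs once. The coordinates of the two infinitesimal characters are obtained by adding $\frac12(n+1-j)$ to the $j$-th term of \eqref{eq interlace}, for $1\leq j\leq2n+1$.

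\subsubsection{The centralizer of $\G_n$}
The algebra $U_{n+1}^{\G_n}$ is generated by the centres of $U_{n+1}$ and $U_n$ (see \cite{kn90}).

\begin{lemma}\label{lem closed}
\begin{enumerate}
\item The space $Q(\m,\n)^{\G_n}$ is spanned by the class of $1$.
\item Fix the lengths of the segments. The condition $Q(\m,\n)\neq0$ is Zariski closed in their centres.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem family}, the $R\otimes R'$-module $\mathbf Q=\mathbf A\otimes_{U_n}\mathbf A'$ is a $\G_n$-equivariant quotient of $U_{n+1}\otimes R\otimes R'$, and its fibres are the spaces $Q(\m,\n)$. The centre of $U_{n+1}$ maps into $R\subset\mathbf A$, and that of $U_n$ maps into $R'\subset\mathbf A'$. Taking $\G_n$-invariants is exact. So $\mathbf Q^{\G_n}$ is generated by $1$ over $R\otimes R'$, and its fibres are the spaces $Q(\m,\n)^{\G_n}$. This proves (1). The locus in (2) is the zero set of the annihilator of $1\in\mathbf Q$.
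\end{proof}

\subsection{Necessity}

\begin{proposition}\label{prop necessary}
If $Q(\m,\n)\neq0$, then $(\m,\n)$ is infinitesimally relevant.
\end{proposition}

\begin{proof}
Put $q_\m(u)=\prod_{x\in\supp\m}(u-x)$. Let $z_N(u)$ be the polynomial with coefficients in the centre of $U_N$ which acts by $\prod_i(u-x_i)$ on modules of infinitesimal character $(x_1,\ldots,x_N)$. Its image in $A(\m)[u]$ is $q_\m(u)$ when $\m$ has size $N$. As the centres vary, $q_{\m^-}$ and $q_{\n^-}$ define monic polynomials $\mathbf q\in R[u]$ and $\mathbf q'\in R'[u]$.

\textbf{The first inclusion.} We claim that $\mathbf q$ divides $z_n(u)$ in $\mathbf A[u]$. Let $\nu$ be dominant and constant on the blocks of $\m$, and let $V_\mu$ occur in $V_\nu$. If $i$ and $i+1$ lie in the same block, then \eqref{eq interlace} forces $\nu_i=\mu_i=\nu_{i+1}$. So the $i$-th coordinate of the infinitesimal character of $V_\mu$ is the midpoint of the $i$-th and $(i+1)$-th coordinates of that of $V_\nu$. These midpoints are exactly the roots of $\mathbf q$ at $\nu+\rho_X$. Hence the remainder of $z_n(u)$ modulo $\mathbf q$ acts by zero on $V_\nu$. The claim follows from Lemma \ref{lem family}(2).

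In $Q(\m,\n)[u]$ we have $z_n(u)\otimes1=q_\n(u)\,(1\otimes1)$. As $1\otimes1\neq0$, the claim shows that $q_{\m^-}$ divides $q_\n$.

\textbf{The second inclusion.} Let $y\in U_{n+1}\otimes_{U_n}\mathbf A'$ be a coefficient of the remainder of $z_{n+1}(u)\otimes1$ modulo $\mathbf q'$. We claim that $y=0$. Let $\mu$ be dominant and constant on the blocks of $\n$. For $v\in V_\mu$ we get an element $yv$ of $U_{n+1}\otimes_{U_n}V_\mu$.

Consider a non-zero $U_{n+1}$-homomorphism from $U_{n+1}\otimes_{U_n}V_\mu$ to an irreducible rational representation $V_\nu$. Then \eqref{eq interlace} holds, so $\mu_i=\nu_{i+1}=\mu_{i+1}$ whenever $i$ and $i+1$ lie in the same block of $\n$. As before, the specialization of $\mathbf q'$ divides the polynomial by which $z_{n+1}(u)$ acts on $V_\nu$. So the homomorphism kills $yv$.

Such homomorphisms separate the elements of $U_{n+1}\otimes_{U_n}V_\mu$. Indeed, these elements are the linear forms on finite jets, at the base point, of sections of $\G_{n+1}\times_{\G_n}V_\mu^*$. The variety $\G_{n+1}/\G_n$ is affine, so every finite jet comes from a global section. The global sections form a sum of irreducible rational representations, and restriction to each of these is a homomorphism of the above kind. Hence $yv=0$.

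Write $y=\sum_ku_k\otimes y_k$, where the $u_k$ belong to a basis of $U_{n+1}$ as a right $U_n$-module. We have shown that every $y_k$ kills every $V_\mu$. So $y=0$ by Lemma \ref{lem family}(2). Passing to $Q(\m,\n)$, we find that $q_{\n^-}$ divides $q_\m$.
\end{proof}

\subsection{Sufficiency}

\begin{proposition}\label{prop sufficient}
If $(\m,\n)$ is infinitesimally relevant, then $Q(\m,\n)\neq0$.
\end{proposition}

\begin{proof}
\textbf{Reduction to chain pairs.} Let $(\widetilde\m,\widetilde\n)$ be as in Lemma \ref{lem chains}. By Theorem \ref{thm oshima}, $Q(\m,\n)$ surjects onto $Q(\widetilde\m,\widetilde\n)$. So we may assume that $(\m,\n)$ is a chain pair. The same theorem allows us to order the segments as we wish.

\textbf{Ordering the chains.} Give each chain one of the types BB, BW, WB, WW according to the colours of its first and last terms. There are $n+1$ black terms and $n$ white terms in all. So there is exactly one more chain of type BB than of type WW. List the chains of type BW first. Next list those of types BB and WW alternately, beginning and ending with BB. List those of type WB last. The concatenation is a sequence of $2n+1$ terms whose colours alternate, beginning and ending with black. Order the segments of $\m$ and $\n$ accordingly.

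\textbf{Interpolation.} Write the $j$-th term of the concatenation as $t_j+\frac12(n+1-j)$. Then $t_j$ is constant along each chain. Translating the chains independently of one another gives an affine space of chain pairs, with one coordinate for each chain.

Suppose that these coordinates are weakly decreasing integers. Put $\nu_i=t_{2i-1}$ and $\mu_i=t_{2i}$. Then $\nu$ and $\mu$ satisfy \eqref{eq interlace}, and they are the weights $\lambda-\rho_X$ attached to $\m$ and $\n$. So $J(\m)$ kills $V_\nu$, the ideal $J(\n)$ kills $V_\mu$, and $V_\mu\subset V_\nu$. The map
\[ U_{n+1}\to\Hom_\C(V_\mu,V_\nu),\qquad u\mapsto u|_{V_\mu}, \]
is non-zero and factors through $Q(\m,\n)$. Thus $Q(\m,\n)\neq0$ on a Zariski dense subset of the affine space. By Lemma \ref{lem closed}(2), the same holds on all of it.
\end{proof}

\subsection{Proof of Theorem \ref{thm branching}}\label{ss final}

Let $\m$ and $\n$ be the multisegments of $\pi$ and $\pi'$. Take $G=\G_{n+1}\times\G_n$, and let $H=\G_n$ be embedded diagonally. Write $\pi^\vee\widehat\otimes\pi'=I(\chi)$, with the blocks ordered so that $\lambda$ is dominant. Then
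\[ \Ext^k_{\G_n}(\pi,\pi')=\Ext^k_H(I(\chi)^\vee,\C). \]

The subgroup $H$ is spherical, because the branching law \eqref{eq interlace} is multiplicity free. So it has finitely many orbits on $X$ \cite{br86}. A point of $X$ is a pair of flags. Its stabilizer consists of the invertible matrices $g$ such that $\operatorname{diag}(g,1)$ preserves the first flag and $g$ preserves the second. This is a Zariski open subset of an affine space of matrices, so it is connected. Hence Theorem \ref{thm reduction} applies, with
\[ d=n^2-\frac{(n+1)^2-\sum_ia_i^2}{2}-\frac{n^2-\sum_jb_j^2}{2}=\sum_i\binom{a_i}{2}+\sum_j\binom{b_j}{2}. \]

We have $A_\lambda=A(-\m)\otimes A(\n)$. Transposition on the second factor gives an $H$-equivariant isomorphism
\[ A_\lambda/A_\lambda\h\cong Q(-\m,-\n). \]
By Propositions \ref{prop necessary} and \ref{prop sufficient}, this space is non-zero if and only if $(-\m,-\n)$ is infinitesimally relevant, that is, if and only if \eqref{eq criterion} holds. In that case its space of invariants is one-dimensional by Lemma \ref{lem closed}(1). All the assertions now follow from Theorem \ref{thm reduction}. \qed

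\subsection{Cohomological Representations}

We end with a class of pairs for which all the dimensions take a simple form.

\begin{corollary}\label{cor cohomological}
In Theorem \ref{thm branching}, suppose that $\Inf(\psi)$ and $\Inf(\psi')$ are the infinitesimal characters of rational representations $V_\nu$ and $V_\mu$ satisfying \eqref{eq interlace}. Let $\mathfrak s\subset\mathfrak{gl}_n(\C)$ be the stabilizer of a point in the open orbit of the variety $X$ of Section \ref{ss final}. Then, for all $i$,
\[ \dim\Ext^{d-i}_{\G_n}(\pi,\pi')=\dim H_i(\mathfrak s,\C). \]
\end{corollary}

\begin{proof}
The line bundle $\LL=\OO(\lambda-\rho_X)$ is a simple equivariant $\D_\lambda$-module. Its space of sections is $V_\nu^*\otimes V_\mu$, so it has a non-zero invariant section. By \eqref{eq invariants}, every $\LL_\lambda(O)$ with $e(O)\neq0$ occurs in $\F_0(\lambda)$. For $i=0$ the sum \eqref{eq second count} is at most $1$, by Theorem \ref{thm branching}. So $\LL$ is the only such module, and it has $e(O)=1$. Hence $\dim\Ext^{d-i}_{\G_n}(\pi,\pi')$ is the generic rank of $\F_i(\lambda)$.

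On the open orbit, the invariant section trivializes $\LL$, and the $\F_i(\lambda)$ are vector bundles. The fibre of $\D_\lambda$ at the chosen point is the right $\h$-module $\C\otimes_{U(\mathfrak s)}U(\h)$. By Shapiro's lemma, the fibre of $\F_i(\lambda)$ is $H_i(\mathfrak s,\C)$.
\end{proof}

\begin{example}
Let $\pi$ be trivial, so that $\nu=0$ and $\mu=0$. Then $\mathfrak s$ is a parabolic subalgebra with block sizes $b_j$, and the corollary gives
\[ \sum_k\dim\Ext^k_{\G_n}(\C,\pi')\,t^k=t^{(n^2-\sum_jb_j^2)/2}\prod_j\prod_{l=1}^{b_j}(1+t^{2l-1}). \]
This agrees with the known cohomology of unitary representations of $\G_n$ \cite{en79}.
\end{example}

\section{Appendix: Proof of Lemma \ref{lem vanishing}}

We follow the argument of \cite{bb81}. Let $\OO(\nu)$ be ample. Evaluation of sections gives an inclusion of homogeneous vector bundles $\OO_X\subset\OO(\nu)\otimes V_\nu^*$. The quotient is filtered by the homogeneous bundles $\mathcal E_\sigma$ attached to irreducible representations of $L$. Each highest weight $\sigma$ that occurs is dominant for $L$, and is a non-zero sum of positive roots.

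The Lie algebra $\g$ acts diagonally on $M\otimes\mathcal E_\sigma$, through twisted differential operators on $\mathcal E_\sigma$. It does so with infinitesimal character $\lambda+\rho_L+\sigma$. For a Weyl group invariant Euclidean structure on the real span of the weights,
\[ |\operatorname{Re}\lambda+\rho_L+\sigma|^2-|\operatorname{Re}\lambda+\rho_L|^2=|\sigma|^2+2(\operatorname{Re}\lambda,\sigma)+2(\rho_L,\sigma)>0. \]
Here $(\operatorname{Re}\lambda,\sigma)\geq0$ because $\lambda$ is dominant and orthogonal to the roots of $L$, and $(\rho_L,\sigma)\geq0$ because $\sigma$ is dominant for $L$. So the infinitesimal character of each $M\otimes\mathcal E_\sigma$ differs from that of $M$. The centre of $U(\g)$ therefore splits the inclusion
\[ M\hookrightarrow M\otimes\OO(\nu)\otimes V_\nu^* \]
as a map of sheaves of vector spaces. In particular this inclusion is injective on cohomology.

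Let $i>0$. A class in $H^i(X,M)$ comes from a coherent $\OO_X$-submodule $M_0$. Choose $\nu$ so large that $H^i(X,M_0\otimes\OO(\nu))=0$. Then the class maps to zero in $H^i(X,M\otimes\OO(\nu)\otimes V_\nu^*)$, and so it is zero. \qed

\end{document}
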